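\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\wt}{\widetilde}
\newcommand{\dg}{d_{\dagger}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}\ }

\begin{document}

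\title[Stable commutator length of surface homeomorphisms]{Surface homeomorphisms with positive stable commutator length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which elements of $\Homeo_0(S)$ have positive stable commutator length, for every closed orientable surface $S$. In genus at least two, they are the homeomorphisms with two periodic orbits, possibly equal, whose trajectories cross in a homotopically essential way. On the torus, they are those whose rotation set has nonempty interior and whose essential factor, in the sense of Garc\'ia-Sassi and Tal, has no positive power conjugate to its inverse. The main step is a rigidity theorem: an axis in the fine curve graph determines the essential factor up to powers and conjugacy.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
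The commutator length $\cl(f)$ of an element of a perfect group is the least number of commutators whose product is $f$. Its \emph{stable commutator length} is $\scl(f)=\lim_n \cl(f^n)/n$. By Bavard's duality \cite{Bav}, $\scl(f)>0$ exactly when some homogeneous quasimorphism does not vanish at $f$. In a group of transformations, one would like to read this property from the dynamics of $f$.

For mapping class groups this has been achieved. A pseudo-Anosov class has zero stable commutator length if and only if one of its positive powers is conjugate to its inverse \cite{BF,CF}. Bestvina, Bromberg and Fujiwara \cite{BBF} settled the general case in terms of the Nielsen--Thurston decomposition. These proofs rest on a discreteness property of the action on the curve graph.

Here we treat the group $G=\Homeo_0(S)$ of homeomorphisms isotopic to the identity of a closed orientable surface $S$. On the sphere, commutator length is bounded and there is nothing to decide \cite{And,BIP}. In positive genus, Bowden, Hensel and Webb \cite{BHW} proved that $G$ carries many quasimorphisms, answering a question of Burago, Ivanov and Polterovich \cite{BIP}. This left the problem of finding which homeomorphisms these quasimorphisms detect.

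\subsection{Fine curve graphs and essential factors}
The quasimorphisms of \cite{BHW} come from the action of $G$ on the fine curve graph, which is Gromov hyperbolic. A torus homeomorphism acts loxodromically exactly when its rotation set has nonempty interior \cite{BHMMW}. Guih\'eneuf and Militon \cite{GM} obtained a counterpart in higher genus. This action is far from discrete, and so it is hard to decide whether an axis can be coarsely reversed.

Several sufficient conditions for $\scl(f)>0$ are known. Dynamically explicit examples appear in \cite{BHW2}, and Jia and Long \cite{JL} found examples attached to proper subsurfaces. The closest earlier work is that of Hensel and Le Roux \cite{HL}. They prove a metric version of weak proper discontinuity on the torus, show that an axis determines the rotation set up to scale, and deduce criteria for positivity. In the other direction, the quasimorphisms of \cite{BHW} vanish on time-one maps of $C^1$ vector fields \cite{LPSW}. To our knowledge, no necessary and sufficient condition was known on any surface of positive genus.

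Our starting point is an idea of Garc\'ia-Sassi and Tal \cite{GT1}. For a torus homeomorphism whose rotation set has nonempty interior, they show that the continua whose iterates remain bounded are uniformly bounded. Collapsing them gives a homeomorphism, the \emph{essential factor}, under which every nontrivial continuum grows without bound. They extended the construction to higher genus in \cite{GT2}. We use this factor to recover the missing discreteness.

\subsection{Statement of results}
From now on $S$ has positive genus and a metric of constant curvature.

\head{Crossing periodic orbits.} Suppose that $S$ has genus at least two, and let $x$ be a periodic point of $f\in G$. Following an isotopy from the identity to $f$ along the orbit of $x$ gives a loop. If this loop is not contractible, the closed geodesic homotopic to it is the \emph{tracking geodesic} of $x$. We say that $f$ has \emph{crossing periodic orbits} if it has two periodic points, possibly equal, whose tracking geodesics intersect transversally. For example, one periodic point with a non-simple tracking geodesic is enough.

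\begin{mainthm}\label{A}
Let $S$ have genus at least two and let $f\in\Homeo_0(S)$. Then $\scl(f)>0$ if and only if $f$ has crossing periodic orbits. In particular, every element acting loxodromically on the fine curve graph has positive stable commutator length.
\end{mainthm}

So, in contrast with mapping class groups, no condition on reversibility is needed. On the torus one is.

\begin{mainthm}\label{B}
Let $f\in\Homeo_0(\T^2)$. Then $\scl(f)>0$ if and only if both of the following hold:
\begin{itemize}
\item the rotation set of $f$ has nonempty interior;
\item no positive power of the essential factor of $f$ is conjugate to its inverse in $\Homeo_0(\T^2)$.
\end{itemize}
Moreover, any element of $\Homeo_0(\T^2)$ conjugating a positive power of an essential factor to its inverse has finite order.
\end{mainthm}

The second item is not automatic. The shears $(x,y+\sin 2\pi x)$ and $(x+\sin 2\pi y,y)$ are both conjugated to their inverses by the translation by $(\frac12,\frac12)$. Their product is thus conjugate to its inverse, although its rotation set is $[-1,1]^2$.

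\head{Axes.} Following \cite{BF}, write $f_1\sim f_2$ if arbitrarily long segments of an axis of $f_1$ can be moved by $G$ uniformly close to an axis of $f_2$, respecting orientations (see Section \ref{sub:fine}).

\begin{mainthm}\label{C}
Let $f_1,f_2\in\Homeo_0(S)$ be loxodromic, with essential factors $g_1,g_2$. Then $f_1\sim f_2$ if and only if there are integers $a,b>0$ such that $g_1^a$ and $g_2^b$ are conjugate in $\Homeo_0(S)$. In that case, the ratio of the translation lengths of $f_1$ and $f_2$ is rational.
\end{mainthm}

On the torus, this strengthens the conclusion of \cite{HL}: the axis determines the whole essential factor up to powers, and the scale is rational. We also obtain the following extension of a result of \cite{LPSW} from flows to all maps of zero entropy.

\begin{maincor}\label{D}
Every homogeneous quasimorphism on $\Homeo_0(S)$ vanishes on the homeomorphisms of zero topological entropy. These homeomorphisms therefore do not boundedly generate $\Homeo_0(S)$.
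\end{maincor}

\subsection{Organization of the article}
Section \ref{sec:prelim} collects the results we quote. The rest of the proof has two halves.

The first half proves positivity. Section \ref{sec:continua} shows that a continuum avoided by curves near both ends of a long segment of an axis is small. It uses uniform versions of two steps of \cite{GT1}: large continua grow in the future or in the past, and continua of opposite types meet. We obtain them from Handel's shadowing estimate \cite{Han} in a branched cover, which is also the setting of \cite{GT2}. Their propagation along paths of curves follows the pattern of Masur and Minsky's nesting argument \cite{MM}. Section \ref{sec:rigidity} deduces Theorem \ref{C}. Its compactness lemma plays the role of the metric property of \cite{HL}, and related arguments for commuting maps appear in \cite{Mar,FH}. Section \ref{sec:sub} passes to subsurfaces.

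The second half proves vanishing. Section \ref{sec:upper} bounds quasimorphisms by a displacement that ignores motion along disjoint curves. The removal of bigons there is inspired by \cite{Mil,BHMMW}. Section \ref{sec:proofs} proves Theorems \ref{A} and \ref{B} and Corollary \ref{D}.

\subsection{Some open questions}
\begin{enumerate}
\item In genus at least two, is $\scl(f)$ bounded below by a function of the translation length of $f$ that is positive on $(0,\infty)$?
\item For which $f$ with $\scl(f)=0$ is the sequence $\cl(f^n)$ bounded?
\item What is the analogous classification on non-orientable surfaces, where stable unboundedness was proved by B\"oke \cite{Bok}?
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
We write $d$ for the distance on $S$, on its universal cover $\wt S$, and between maps. In genus at least two, each $f\in G$ has a unique lift $\wt f$ commuting with the deck group. This \emph{canonical lift} depends continuously on $f$, and $G$ is torsion-free. On the torus, $\wt f$ is any lift, and $\rho(\wt f)$ is its rotation set, a compact convex subset of $\R^2$ \cite{MZ}.

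\head{Quasimorphisms.} A \emph{homogeneous quasimorphism} is a map $\varphi:G\to\R$ with $\varphi(f^n)=n\varphi(f)$ and with finite \emph{defect}
\[\Delta(\varphi)=\sup_{f,h}|\varphi(fh)-\varphi(f)-\varphi(h)|.\]
It is invariant under conjugation and additive on commuting elements, and it is bounded by $\Delta(\varphi)$ on commutators. A map with finite defect $\Delta$ lies within $\Delta$ of a homogeneous quasimorphism, whose defect is at most $4\Delta$.

\head{Negligible homeomorphisms.} For an open subset $V$ of a surface, let $G_V$ be the group of homeomorphisms isotopic to the identity by an isotopy compactly supported in $V$. This group is perfect. Also, there is a neighbourhood $\cU$ of the identity in $G$ whose elements are products of a bounded number of homeomorphisms supported in disks \cite{And,EK}. We call $u$ \emph{negligible} if $u\in G_V$, where $V$ is a finite disjoint union of open disks and annuli. The next lemma is the displacement trick of \cite{BIP}.

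\begin{lemma}\label{lem:negl}
Every homogeneous quasimorphism $\varphi$ vanishes on negligible elements. Hence $|\varphi|\le C\Delta(\varphi)$ on $\cU$, where $C$ depends only on $S$.
\end{lemma}

\begin{proof}
Write $u$ as a product of $r$ commutators of elements of $G_V$, all supported in a compact set $K\subset V$. For each $m$ there are $h_1,\dots,h_m\in G$ such that the sets $h_i(K)$ are pairwise disjoint. The product of the commuting elements $h_iuh_i^{-1}$ is again a product of $r$ commutators. So $m|\varphi(u)|\le 2r\Delta(\varphi)$ for every $m$.
\end{proof}

\subsection{The fine curve graph}\label{sub:fine}
A \emph{curve} will be an essential simple closed curve. The \emph{fine curve graph} has the curves as vertices. Two curves are adjacent if they are disjoint or, on the torus, if they meet in one point. The graph is connected and Gromov hyperbolic \cite{BHW,BHMMW}. We write $\dg$ for its distance and fix a base curve $\alpha$. If $h$ is close enough to the identity, then $\dg(h\alpha,\alpha)\le2$, since both curves miss a parallel copy of $\alpha$.

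An element $f$ is \emph{loxodromic} if $\tau(f)=\lim_n\dg(\alpha,f^n\alpha)/n$ is positive. Its \emph{axis} is
\[a_f(t)=f^{\lfloor t/\tau(f)\rfloor}\alpha,\qquad t\in\R.\]
By hyperbolicity, $\dg(a_f(t),a_f(t'))$ differs from $|t-t'|$ by a bounded amount. For loxodromic $f_1,f_2$ and $T\in(0,\infty]$, put
\[\cT_D^T(f_1,f_2)=\{h\in G:\ \dg(h\,a_{f_1}(t),a_{f_2}(t))\le D\ \text{ for all }|t|<T\},\]
and $\cT_D=\cT_D^\infty$. We write $f_1\sim f_2$ if there is $D$ such that $\cT_D^T(f_1,f_2)\neq\varnothing$ for all finite $T$. By the Morse lemma, this is the equivalence relation of \cite{BF}.

\begin{theorem}[Bestvina--Fujiwara \cite{BF}]\label{thm:BF}
If $f$ is loxodromic and $f\not\sim f^{-1}$, then some homogeneous quasimorphism does not vanish at $f$.
\end{theorem}

The set $\cS(f)=\bigcup_D\cT_D(f,f)$ is a group, and it contains the centralizer of every nonzero power of $f$. Each $\cT_D(f,f)$ is invariant under conjugation by $f$. The Morse lemma gives $D_0=D_0(f)$ such that:
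\begin{enumerate}
\item[(S1)] if $u\in\cS(f)$ and $\dg(u\alpha,\alpha)\le2$, then $u\in\cT_{D_0}(f,f)$;
\item[(S2)] every coset of $\langle f\rangle$ in $\cS(f)$ meets $\cT_{D_0}(f,f)$.
\end{enumerate}

\subsection{Essential factors}
We say that $f$ is \emph{relatively pseudo-Anosov} if there is a finite invariant set $P$ such that $f$ is isotopic relative to $P$ to a pseudo-Anosov map of $S\setminus P$.

\begin{theorem}[\cite{LM,BHMMW,GM}]\label{thm:lox}
An element $f\in G$ is loxodromic if and only if it is relatively pseudo-Anosov. On the torus, this happens if and only if $\rho(\wt f)$ has nonempty interior.
\end{theorem}

A continuum $K\subset\wt S$ is \emph{dynamically bounded} for $f$ if the sets $\wt f^n(K)$, $n\in\Z$, have uniformly bounded diameter.

\begin{theorem}[Garc\'ia-Sassi--Tal \cite{GT1,GT2}]\label{thm:GT}
Let $f\in G$ be relatively pseudo-Anosov. Collapsing the maximal dynamically bounded continua defines a surjection $q:S\to S$, homotopic to the identity and with cellular fibres, and an element $g\in G$ with $qf=gq$. Every dynamically bounded continuum for $g$ is a point.
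\end{theorem}

The map $g$ is the \emph{essential factor} of $f$. It is well defined up to conjugacy in $G$. The equality of translation lengths in the next lemma is also proved in \cite{FHL}.

\begin{lemma}\label{lem:fg}
With this notation, $\tau(g)=\tau(f)$ and $f\sim g$. Moreover, $\varphi(f)=\varphi(g)$ for every homogeneous quasimorphism $\varphi$.
\end{lemma}

\begin{proof}
A cellular map of a surface is a uniform limit of homeomorphisms \cite[\S25]{Dav}. So let $k_i\to q$ with $k_i\in G$. For each $n$, we have $k_if^nk_i^{-1}\to g^n$. By Lemma \ref{lem:negl}, $\varphi(f^n)-\varphi(g^n)$ is bounded independently of $n$, and hence $\varphi(f)=\varphi(g)$.

Let $\alpha'$ be a curve disjoint from $\alpha$. For all large $i$ and $j$, the curves $k_i^{-1}\alpha$ and $k_j^{-1}\alpha'$ are disjoint. So $\dg(k_i^{-1}\alpha,\alpha)\le D$ for some $D$ independent of $i$. For each $n$ and all large $i$, it follows that $\dg(k_if^n\alpha,g^n\alpha)\le D+2$. This gives the other two claims.
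\end{proof}

We call $g\in G$ a \emph{model} if it is loxodromic and all its dynamically bounded continua are points. Essential factors and their inverses are models.

\subsection{Tracking geodesics}
Let $S$ have genus at least two and let $\mu$ be an ergodic measure of $f\in G$. For $\mu$-almost every $x$, with lift $\wt x$, the ratio $d(\wt x,\wt f^n\wt x)/n$ converges to a constant $\vartheta_\mu\ge0$. We use the following part of the theory of Garc\'ia-Sassi, Guih\'eneuf and Lessa (see also \cite[\S3]{GM}).

\begin{theorem}[\cite{GGL}]\label{thm:GGL}
If $\vartheta_\mu>0$, then for $\mu$-almost every $x$ there is a unit speed geodesic $\gamma_x$ of $\wt S$ with $d(\wt f^n\wt x,\gamma_x(n\vartheta_\mu))=o(|n|)$. If $f$ has no crossing periodic orbits, then there is a geodesic lamination $\Lambda$ of $S$ such that $\gamma_x$ projects to a leaf of $\Lambda$, for every such $\mu$ and $\mu$-almost every $x$.
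\end{theorem}

\section{Continua along an axis}\label{sec:continua}

Fix a model $g$. This section is devoted to the following statement.

\begin{proposition}\label{prop:small}
For all $D,\varepsilon>0$ there is $T$ with the following property. Suppose that a continuum $K\subset S$ misses a curve within distance $D$ of $a_g(T)$, and also misses a curve within distance $D$ of $a_g(-T)$. Then $K$ has diameter less than $\varepsilon$.
\end{proposition}

\subsection{Widths}
By Theorem \ref{thm:lox}, $g$ is isotopic relative to a finite set $P$ to a pseudo-Anosov map $A$, with dilatation $\lambda>1$. Regard the points of $P$ as cone points of order two, and let $X$ be the universal cover of this hyperbolic orbifold. The foliations of $A$ lift to $X$ without one-pronged singularities. They make $X$ a singular flat $\mathrm{CAT}(0)$ plane, quasi-isometric to $\mathbb H^2$, on which the deck group acts properly and cocompactly.

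We recall some standard facts \cite{FLP,Han}. Half-leaves project to dense subsets of $S$, and no leaf segment joins two singularities. The transverse measures define pseudodistances $d^u$ and $d^s$ on $X$, which measure length in the unstable and stable directions. Both are realized by flat geodesics. A lift of $A$ multiplies $d^u$ by $\lambda$ and $d^s$ by $\lambda^{-1}$. We give $X$ the proper metric $\max(d^u,d^s)$.

For a continuum $K\subset X$, let $w^u(K)$ and $w^s(K)$ be its diameters for $d^u$ and $d^s$. A lift $\bar g$ of $g$ to $X$ is at bounded distance from a lift of $A$. So for some constant $C$,
\[w^u(\bar gK)\ge\lambda w^u(K)-C,\qquad w^s(\bar gK)\le\lambda^{-1}w^s(K)+C.\]
Put $\kappa=(1+\lambda)/2$. For a sufficiently large $R$, which we now fix, we obtain
\begin{equation}\label{eq:grow}
w^u(K)\ge R,\ \ w^s(K)\le2R\quad\Longrightarrow\quad w^u(\bar gK)\ge\kappa\, w^u(K),\ \ w^s(\bar gK)\le 2R.
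\end{equation}
The same holds for $\bar g^{-1}$, with $u$ and $s$ exchanged.

A continuum in $X$ satisfying the left side of \eqref{eq:grow} is a \emph{$u$-piece}, and \emph{$s$-pieces} are defined symmetrically. A continuum in $S$ is \emph{$u$-large} if it contains the projection of a $u$-piece, and likewise for \emph{$s$-large}. Being $u$-large is preserved by $g$, and being $s$-large is preserved by $g^{-1}$.

\begin{lemma}\label{lem:dich}
\begin{enumerate}
\item Every curve is $u$-large or $s$-large, and there are curves of each kind.
\item For each $\varepsilon>0$ there is $m_\varepsilon$ such that, if a continuum $K\subset S$ has diameter at least $\varepsilon$, then $g^mK$ is $u$-large or $s$-large for some $|m|\le m_\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
A continuum in $X$ of diameter greater than $2R$ contains a $u$-piece or an $s$-piece. Indeed, intersect it with the closed ball of radius $R$ about one of its points. By boundary bumping, the component of that point reaches the boundary of the ball.

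(1) A curve is essential, so its preimage in $X$ contains continua of arbitrarily large diameter. For the second claim, complete a long arc of a regular leaf of either foliation to a curve.

(2) Otherwise there are continua $K_n$ of diameter at least $\varepsilon$ such that $g^mK_n$ is of neither kind for $|m|\le n$. Lifting small subcontinua of a fixed size, we get continua $\bar K_n$ in a compact subset of $X$, with diameters bounded away from zero, such that $\bar g^m\bar K_n$ has diameter at most $2R$ for $|m|\le n$. A Hausdorff limit is a nontrivial continuum all of whose iterates have diameter at most $2R$. The natural map $X\to\wt S$ is equivariant and has discrete fibres. It therefore sends this limit to a nontrivial dynamically bounded continuum, which is impossible for a model.
\end{proof}

\subsection{Continua of opposite types}

\begin{lemma}\label{lem:cross}
There is $R'$ such that, if $K$ is a $u$-piece with $w^u(K)\ge R'$ and $K'$ is an $s$-piece with $w^s(K')\ge R'$, then their projections to $S$ intersect.
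\end{lemma}

\begin{proof}
Take a point $o\in X$, not over $P$, whose two leaves are regular, and a large generic number $r>4R+1$. Consider the two stable leaves that cross the unstable leaf of $o$ at distance $r$ from $o$. Let $L_1,L_2$ be the closed half-planes they bound that do not contain $o$. Define $M_1,M_2$ by exchanging the two foliations. The four half-planes are pairwise disjoint when $r$ is large. Otherwise four leaves would bound a Euclidean square of side $r$, and $X$ is Gromov hyperbolic. Their cyclic order at infinity is $L_1,M_1,L_2,M_2$.

We claim that every $u$-piece $K$ with $w^u(K)$ large enough has a deck translate that meets $L_1$ and $L_2$ and misses $M_1\cup M_2$. Suppose that $u$-pieces $K_n$ with $w^u(K_n)\to\infty$ contradict this. Take $x_n,y_n\in K_n$ with $d^u(x_n,y_n)\to\infty$. Since $d^s(x_n,y_n)\le2R$, the geodesic $[x_n,y_n]$ has subsegments whose $d^u$-length tends to infinity and whose $d^s$-length tends to zero. After deck translations and extraction, these converge to a geodesic containing an unstable half-leaf. This half-leaf has dense projection. After one more deck translation, it passes as close to $o$ as we like and enters the interiors of $L_1$ and $L_2$.

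So for large $n$, the segment $[x_n,y_n]$ meets both interiors and has a point $z$ with $d^s(z,o)\le1$. A geodesic crosses a regular leaf at most once, so one of $x_n,y_n$ is in $L_1$ and the other is in $L_2$. Also $d^s(z,x_n)\le 2R$, so every point of $K_n$ is within $d^s$-distance $4R+1<r$ of $o$. Hence $K_n$ misses $M_1\cup M_2$. This contradiction proves the claim.

In the same way, a translate of $K'$ meets $M_1$ and $M_2$ and misses $L_1\cup L_2$. For these translates, $L_1\cup K\cup L_2$ separates $M_1$ from $M_2$. So $K'$ meets $K$.
\end{proof}

\begin{lemma}\label{lem:N}
There is $N$ such that, if $K\subset S$ is $u$-large and $g^{2N}K'$ is $s$-large, then $K\cap K'\ne\varnothing$. If $K$ and $K'$ are curves, they have at least two common points.
\end{lemma}

\begin{proof}
By \eqref{eq:grow}, $g^NK$ contains the projection of a $u$-piece with $w^u\ge\kappa^NR$. Likewise $g^NK'$ contains the projection of an $s$-piece with $w^s\ge\kappa^NR$. So the first claim follows from Lemma \ref{lem:cross} once $\kappa^NR\ge R'$.

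Now suppose that $K,K'$ are curves with $K\cap K'=\{p\}$. The preimage of $K$ in $X$ is a locally finite graph, so it contains a $u$-piece $I$ which is an arc with $w^u(I)=R$. As $I$ has diameter at most $2R$, it contains at most $n_0$ points over $p$, where $n_0$ depends only on $X$ and $R$. Hence $\bar g^NI$ has a subarc with $w^u\ge\kappa^NR/(n_0+2)$ and $w^s\le 2R$ that has no point over $g^Np$. If $\kappa^NR\ge(n_0+2)\max(R,R')$, Lemma \ref{lem:cross} yields a second point of $g^NK\cap g^NK'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Suppose that $K$ has diameter at least $\varepsilon$. We will bound $T$. Take $m$ from Lemma \ref{lem:dich}(2). We assume that $g^mK$ is $u$-large. The other case is symmetric and uses $a_g(T)$.

Fix an $s$-large curve $\alpha_s$, and write $a_g(-T)=g^{-j}\alpha$. By hypothesis there is a path $\beta_0,\dots,\beta_l=g^{-j}\alpha_s$ in the fine curve graph, with $\beta_0\cap K=\varnothing$ and $l\le D+\dg(\alpha,\alpha_s)$. By Lemma \ref{lem:N}, the curve $g^{m+2N}\beta_0$ is not $s$-large. So it is $u$-large, by Lemma \ref{lem:dich}(1). Repeating this along the path, we find that $g^{m+2N(i+1)}\beta_i$ is not $s$-large for any $i\le l$.

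On the other hand, $g^n\alpha_s$ is $s$-large for all $n\le0$. Taking $i=l$ gives $j<m_\varepsilon+2N(l+1)$. This bounds $T$ in terms of $D$ and $\varepsilon$.
\end{proof}

\section{Rigidity of axes}\label{sec:rigidity}

We now show that only finitely many homeomorphisms carry the axis of one model uniformly close to the axis of another. Theorem \ref{C} will follow by the pigeonhole principle.

\subsection{Compactness and discreteness}

\begin{lemma}\label{lem:compact}
Let $g_1,g_2$ be models, and let $h_n\in\cT_D^{T_n}(g_1,g_2)$ with $T_n\to\infty$. Then a subsequence converges in $G$ to an element of $\cT_{D+2}(g_1,g_2)$. In particular, $\cT_D(g_1,g_2)$ is relatively compact in $G$.
\end{lemma}

\begin{proof}
Given $\varepsilon$, take $T$ from Proposition \ref{prop:small} for $g_2$, $D+1$ and $\varepsilon$. For $t=\pm T$, choose a curve disjoint from $a_{g_1}(t)$. There is $\delta>0$ such that, for each of these two values of $t$, a continuum $K$ of diameter less than $\delta$ misses either $a_{g_1}(t)$ or the chosen curve. When $T_n>T$, the continuum $h_nK$ then misses a curve within distance $D+1$ of $a_{g_2}(t)$, for both values of $t$. So it has diameter less than $\varepsilon$.

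Thus $(h_n)$ is equicontinuous. So is $(h_n^{-1})$, by symmetry. A subsequence converges to some $h\in G$. For each $t$ and all large $n$ in the subsequence, $\dg(h\,a_{g_1}(t),h_na_{g_1}(t))\le2$.
\end{proof}

\begin{lemma}\label{lem:discrete}
If $g$ is a model, then $\cS(g)$ is a discrete subgroup of $G$.
\end{lemma}

\begin{proof}
Write $\cT=\cT_{D_0}(g,g)$. By (S1), there is a small $\varepsilon_0$ such that every $u\in\cS(g)$ with $d(u,\id)\le\varepsilon_0$ lies in $\cT$. For such $u$, we let $\wt u$ be the lift within $\varepsilon_0$ of the identity. Suppose that $h_n\to\id$, with $h_n\in\cS(g)\setminus\{\id\}$.

\head{Step 1. Some power of $h_n$ is not $\varepsilon_0$-close to the identity.} Otherwise $\langle h_n\rangle\subset\cT$ is relatively compact, so a sequence of positive powers of $h_n$ converges to the identity. Their lifts converge uniformly to the identity. Hence $\wt h_n$ extends to a recurrent homeomorphism of the sphere $\wt S\cup\{\infty\}$. By Kolev and P\'erou\`eme \cite{KP}, a nontrivial recurrent orientation-preserving homeomorphism of the sphere has exactly two fixed points. So $\wt h_n$ has exactly one fixed point in $\wt S$. This is absurd, because its fixed set is invariant under the deck group.

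\head{Step 2. Building a continuum.} Let $m_n$ be the largest integer such that $d(h_n^j,\id)\le\varepsilon_0$ for all $0\le j\le m_n$. For large $n$ we have $d(h_n^{m_n},\id)\ge\varepsilon_0/2$. Choose $x_n$ in a fixed compact subset of $\wt S$ with $d(\wt h_n^{m_n}x_n,x_n)\ge\varepsilon_0/2$, and put
\[K_n=\{\wt h_n^j(x_n):0\le j\le m_n\}.\]
Consecutive points of $K_n$ are at distance tending to zero. So a subsequence converges to a nontrivial continuum $K$.

\head{Step 3. The continuum is dynamically bounded.} Let $k\in\Z$ and $0\le j\le m_n$. The map $v=\wt g^k\wt h_n^j\wt g^{-k}$ is a lift of an element of the relatively compact set $\cT$. We claim that $d(v,\id)\le M$, with $M$ independent of $k$, $j$ and $n$.

In genus at least two, this holds because $v$ is a canonical lift. On the torus, relative compactness bounds the diameter of the image of $v-\id$. The convex hull of that image contains $\rho(v)=\rho(\wt h_n^j)$, which is within $\varepsilon_0$ of the origin. This proves the claim.

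Hence $\wt g^kK_n$ lies in the ball of radius $M$ about $\wt g^kx_n$. In the limit, $\wt g^kK$ has diameter at most $2M$ for every $k$. This is impossible for a model.
\end{proof}

\begin{corollary}\label{cor:finite}
If $g_1,g_2$ are models, each set $\cT_D(g_1,g_2)$ is finite. Moreover, $\langle g_1\rangle$ has finite index in $\cS(g_1)$.
\end{corollary}

\begin{proof}
Otherwise Lemma \ref{lem:compact} gives a convergent sequence of distinct elements $h_n\in\cT_D(g_1,g_2)$. The nontrivial elements $h_{n+1}h_n^{-1}$ of $\cS(g_2)$ then tend to the identity, contradicting Lemma \ref{lem:discrete}. The second claim follows from (S2).
\end{proof}

\subsection{Proof of Theorem C}

\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{lem:fg}, $f_1\sim f_2$ if and only if $g_1\sim g_2$. If $hg_1^ah^{-1}=g_2^b$ with $a,b>0$, then $a\tau(g_1)=b\tau(g_2)$, and $h$ lies in some $\cT_D(g_1,g_2)$. So $g_1\sim g_2$, and the ratio of the translation lengths is rational.

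Conversely, suppose that $g_1\sim g_2$. Lemma \ref{lem:compact} gives an element $h$ of some $\cT_D(g_1,g_2)$. Put $\theta=\tau(g_1)/\tau(g_2)$. The maps $g_2^{-\lfloor\theta k\rfloor}hg_1^k$, for $k\in\Z$, all belong to one set $\cT_{D'}(g_1,g_2)$, which is finite. So two of them agree, say for $k>l$. This means that
\[hg_1^{k-l}h^{-1}=g_2^{\lfloor\theta k\rfloor-\lfloor\theta l\rfloor}.\]
The exponent on the right is nonnegative, and it is nonzero because $g_1$ has infinite order.
\end{proof}

\begin{proposition}\label{prop:chiral}
Let $f\in G$ be loxodromic, with essential factor $g$. Then $\scl(f)=0$ if and only if $hg^ah^{-1}=g^{-a}$ for some $h\in G$ and $a>0$. Any such $h$ has finite order. In genus at least two, $\scl(f)>0$.
\end{proposition}

\begin{proof}
If such an $h$ exists, every homogeneous quasimorphism vanishes at $g$, and hence at $f$ by Lemma \ref{lem:fg}. Conversely, if $\scl(f)=0$, then $f\sim f^{-1}$ by Theorem \ref{thm:BF}. The essential factor of $f^{-1}$ is $g^{-1}$. So Theorem \ref{C} gives $hg^ah^{-1}=g^{-b}$ with $a,b>0$, and comparing translation lengths gives $a=b$.

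The element $h^2$ commutes with $g^a$, so it belongs to $\cS(g)$. By Corollary \ref{cor:finite}, $h^{2r}=g^{aj}$ for some $r>0$ and $j\in\Z$. Conjugation by $h$ fixes the left side and inverts the right side. Thus $j=0$, and $h$ has finite order.

In genus at least two, $G$ is torsion-free. We would then get $h=\id$ and $g^{2a}=\id$, which is false.
\end{proof}

\section{Passing to subsurfaces}\label{sec:sub}

In this section $S$ has genus at least two. We use covering spaces to deduce one implication of Theorem \ref{A} from the loxodromic case.

\begin{proposition}\label{prop:pos}
If $f\in G$ has crossing periodic orbits, then $\scl(f)>0$ and $f$ has positive topological entropy.
\end{proposition}

\begin{proof}
We may replace $f$ by a power. Let $P$ consist of two fixed points, possibly equal, whose tracking geodesics cross. After taking a further power, the Nielsen--Thurston classification gives a multicurve $\Gamma\subset S\setminus P$ and a map $f_0$ isotopic to $f$ relative to $P$, with the following properties. The map $f_0$ preserves each component of $\Gamma$ and of $S\setminus\Gamma$. On each component of $S\setminus(\Gamma\cup P)$, it is isotopic to the identity or to a pseudo-Anosov map.

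\head{Step 1. Finding a pseudo-Anosov piece.} The components of $\Gamma$ that are essential in $S$ cut $S$ into annuli and subsurfaces of negative Euler characteristic. The canonical lift $\wt f_0$ is at bounded distance from the identity. So it preserves each lift of these curves and each of its two sides. It therefore preserves each lift of these annuli and subsurfaces.

If a point of $P$ lies in one of the annuli, its tracking geodesic is homotopic to a power of the core. Such geodesics do not cross. Hence some $x\in P$ lies in one of the subsurfaces $\Sigma$ with $\chi(\Sigma)<0$. Let $Y$ be the complement in $\Sigma$ of the closed disks bounded by components of $\Gamma$.

We claim that $f_0$ is pseudo-Anosov on $Y\setminus P$. Otherwise there is an isotopy of $Y$ from the identity to $f_0$, fixing $P\cap Y$. Lift it to the preimage of $Y$ in a lift of $\Sigma$, which is connected. The lifted isotopy ends at a lift of $f_0$ commuting with $\pi_1(\Sigma)$. This must be $\wt f_0$, since $\pi_1(\Sigma)$ has trivial centralizer in $\pi_1(S)$. So $\wt f_0$ fixes the lifts of $P\cap Y$ in this region and preserves each lifted disk. In particular, it fixes a lift of $x$. Then the loop of $x$ is contractible, a contradiction.

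The claim implies that $f$ has positive entropy \cite{FLP}.

\head{Step 2. Changing the surface.} Choose a finite cover $\Sigma'$ of $\Sigma$ of genus at least two, corresponding to a subgroup $H<\pi_1(\Sigma)$. Let $S'$ be the closed surface obtained from $\wt S/H$ by adding one point at each end. It contains $\Sigma'$ as the complement of finitely many disks. Canonical lifts commute with $H$, and isotopies lift to proper isotopies. We thus get a homomorphism
\[\Phi:G\longrightarrow\Homeo_0(S').\]

Let $P'$ consist of the added points and the points of $\Sigma'$ over $P$. This set is finite and invariant under $\Phi(f_0)$. The maps $\Phi(f)$ and $\Phi(f_0)$ are isotopic relative to $P'$. The preimage $Y'$ of $Y$ in $\Sigma'$ is connected, and $\Phi(f_0)$ is isotopic to a pseudo-Anosov map on $Y'\setminus P'$. Each component of $S'\setminus Y'$ is a disk that meets $P'$.

Take a power fixing $P'$ pointwise, and keep only one marked point in each of these disks. We see that this power of $\Phi(f)$ is relatively pseudo-Anosov on $S'$. By Theorem \ref{thm:lox} and Proposition \ref{prop:chiral}, $\scl(\Phi(f))>0$. Homomorphisms do not increase stable commutator length, so $\scl(f)>0$.
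\end{proof}

\section{Upper bounds for quasimorphisms}\label{sec:upper}

Let $S$ have genus at least two, and let $\cA$ be a geodesic pants decomposition. For $x,y\in\wt S$, let $d_\cA(x,y)$ be the least $m\ge1$ for which there is a chain $x=x_0,\dots,x_m=y$ of the following kind. Two consecutive points are either at distance less than $1$, or both in the open $1$-neighbourhood of one lift of a curve of $\cA$. The function $d_\cA$ is deck-invariant and upper semicontinuous, satisfies the triangle inequality, and is at most $d+1$. Put
\[D_\cA(f)=\max_{x\in\wt S}d_\cA(x,\wt fx).\]
The purpose of this section is to prove the following bound.

\begin{proposition}\label{prop:upper}
There is $C=C(S,\cA)$ such that $|\varphi(f)|\le C\,\Delta(\varphi)\,D_\cA(f)$ for every homogeneous quasimorphism $\varphi$ and every $f\in G$.
\end{proposition}

We will write $\varphi$ as a sum of one term for each pair of pants and a remainder, and bound these separately. The letter $C$ denotes constants that do not depend on $\varphi$ or $f$.

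\subsection{Cutting along curves}
In genus at least two, let $\cB$ be the boundary of a union of disjoint closed collars of the curves of $\cA$. On the torus, which we also allow in this subsection, let $\cB$ consist of the two circles $\{y\in\frac12\Z\}$. The closures of the components of $S\setminus\cB$ will be called \emph{blocks}. They are annuli or pairs of pants. We give them two colours, so that each curve of $\cB$ separates blocks of different colours. The lifted blocks are the vertices of a tree, dual to the preimage of $\cB$.

\begin{lemma}\label{lem:tree}
Let $\psi$ be a homogeneous quasimorphism that vanishes on $G_V$ whenever $V$ is the interior of a block. Let $f\in G$. Suppose that, for each lift $b$ of a curve of $\cB$, the lifted blocks meeting $\wt f(b)$ form a subtree of diameter at most $k$. Then $|\psi(f)|\le C\Delta(\psi)(k+1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:negl}, we may perturb $f$ so that it is smooth and $\beta=f(\cB)$ is transverse to $\cB$. This increases $k$ by at most $2$.

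Fix a colour. In the blocks of that colour, consider the arcs of $\beta$ that cut off a disk together with a boundary segment. These disks are nested or disjoint. Push the outermost ones across $\cB$ simultaneously. This \emph{move} is performed by a single negligible element, supported in disjoint disks.

A move does not make any lift of a component of $\beta$ meet a new lifted block. Suppose that the subtree met by such a lift is not a single vertex, and that $v$ is one of its leaves. All the arcs of the lift in $v$ have both ends on the same boundary line of $v$. So a move of the colour of $v$ removes them. Hence two moves, one of each colour, decrease the diameter of every such subtree. After at most $2(k+2)$ moves, $\beta$ is disjoint from $\cB$.

Now the curves of $\beta\cup\cB$ in each isotopy class lie in an annulus, and these annuli can be taken disjoint. So one more negligible element takes $\beta$ to $\cB$. Composing $f$ with all these elements gives $r\in G$ preserving $\cB$. It preserves each curve of $\cB$ and its sides. (On the torus, we may first have to compose with a translation of order two, on which $\psi$ vanishes.)

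After composing with an element supported in collars of $\cB$, which is negligible, we may assume that $r$ is the identity near $\cB$. The mapping class group of a block is generated by boundary twists. So $r$ is a product of one element of $G_V$ for the interior $V$ of each block, and of a product $t$ of twists about curves parallel to $\cB$. Since $t\in G$, the twists in each isotopy class cancel, and $t$ is negligible.

We have written $f$ as a product of at most $C(k+1)$ elements, each of which either lies in $\cU$ or has $\psi=0$.
\end{proof}

\subsection{Pairs of pants}
We return to genus at least two and fix $\varphi$, with defect $\Delta$. Let $B$ be a block that is a pair of pants, and let $S_B=\wt S/\pi_1(B)$. This cover contains a copy of $B$, whose complement consists of three open annuli. The canonical lift of $f\in G$ induces a homeomorphism $f_B$ of $S_B$.

Fix an embedding of $S_B$ onto the interior of the geodesic pair of pants containing $B$, equal to the covering map on $B$. Through this embedding we regard $G_{S_B}$ as a subgroup of $G$, so that $\varphi$ is defined on it.

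A \emph{truncation} of $f$ is an element $u\in G_{S_B}$ that agrees with $f_B$ on $B$. By the isotopy extension theorem \cite{EK}, there are truncations agreeing with $f_B$ on any given compact set.

\begin{lemma}\label{lem:phiB}
There is a homogeneous quasimorphism $\varphi_B$ on $G$ such that:
\begin{enumerate}
\item $\Delta(\varphi_B)\le C\Delta$, and $|\varphi_B(f)-\varphi(u)|\le C\Delta$ for every truncation $u$ of $f$;
\item $\varphi_B=\varphi$ on $G_V$ when $V$ is the interior of $B$, and $\varphi_B=0$ on $G_V$ when $V$ is the interior of another block.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u,u'$ are truncations of $f$, then $u^{-1}u'$ is supported in three disjoint peripheral annuli. It has no twisting in any of them, since it belongs to $G_{S_B}$. So it is negligible, and $|\varphi(u)-\varphi(u')|\le\Delta$.

Choose a truncation $u$ of each $f$ and put $F(f)=\varphi(u)$. Given $f,f'\in G$, take a truncation $u'$ of $f'$, and a truncation $u$ of $f$ that also agrees with $f_B$ on $f'_B(B)$. Then $uu'$ is a truncation of $ff'$. Hence $F$ has defect at most $4\Delta$. Its homogenization $\varphi_B$ satisfies (1).

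In the first case of (2), $f^n$ is a truncation of itself for every $n$. In the second case, the identity is a truncation of $f^n$. So (2) follows from (1).
\end{proof}

\begin{lemma}\label{lem:pants}
For every $f\in G$, we have $|\varphi_B(f)|\le C\Delta\,D_\cA(f)$.
\end{lemma}

\begin{proof}
Let $a_1,a_2,a_3$ be the complete geodesics of $S_B$ that extend the three seams of its convex core. They cut $S_B$ into two disks, and each $S_B\setminus a_i$ is an annulus. Their lifts cut $\wt S$ into regions, which we label by the elements of
\[W=\langle a_1,a_2,a_3\mid a_1^2=a_2^2=a_3^2=1\rangle,\]
so that crossing a lift of $a_i$ multiplies the label on the right by $a_i$.

For $w\in W$, let $\|w\|$ be the least number of factors needed to write $w$ as a product of words that each involve at most two of the letters. Equivalently, cut the reduced word of $w$, starting from the left, into maximal subwords with at most two distinct letters. Then $\|w\|$ is the number of these subwords.

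\head{Step 1. The image of a line.} A complementary half-plane of the lifted convex core meets lifts of only two of the $a_i$. Each lift of a curve of $\cA$ lies in the closure of one such half-plane. Also, a segment of length $1$ crosses boundedly many lifts of the $a_i$. It follows that points $x,y$ in regions labelled $w,w'$ satisfy
\begin{equation}\label{eq:norm}
\|w^{-1}w'\|\le C\,d_\cA(x,y).
\end{equation}

Let $\beta_0\subset S_B$ be a line parallel to $a_3$, contained in one of the two disks. Let $\wt\beta_0$ be its lift in the region labelled $1$. Take a compact pair of pants $Q\subset S_B$ that contains the convex core, meets $\beta_0$ in one arc, and is so large that $f_B(Q)$ also contains the convex core. Let $u$ be a truncation agreeing with $f_B$ on $Q$, and let $\wt u$ be its lift commuting with $\pi_1(B)$.

The maps $\wt u$ and $\wt f$ agree on the part of $\wt\beta_0$ over $Q$. Each of the two remaining rays is sent by $\wt u$ into one complementary half-plane of the lifted core. By \eqref{eq:norm}, the line $\wt u(\wt\beta_0)$ meets only regions with $\|w\|\le k$, where $k\le C\,D_\cA(f)$.

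By Lemma \ref{lem:negl}, we may perturb $u$ so that $\beta=u(\beta_0)$ is smooth and transverse to the $a_i$. As $u$ has compact support, the crossings of $\beta$ spell a finite word. This word describes a closed path, based at $1$, in the Cayley tree of $W$.

\head{Step 2. Three moves.} Let $M_i$ be the operation that repeatedly deletes squares of the two letters other than $a_i$, until none is left. A square $a_ja_j$ corresponds to a subarc of $\beta$, in one of the two disks, with both ends on $a_j$. An innermost such arc can be pushed across $a_j$ by an isotopy compactly supported in $S_B\setminus a_i$. So the whole operation $M_i$ is performed by a single negligible element. It adds no vertex to the path.

Suppose that the path lies in $\{\|w\|\le k\}$, with $k\ge1$. A connected component of $\{\|w\|=k\}$ is entered through one edge. Call its label $x$, and call the other two letters $y$ and $z$. The component consists of the entry vertex and two rays issuing from it, labelled $yxyx\cdots$ and $zxzx\cdots$. An excursion into one of these rays is a closed path using only two letters, so one of the three operations erases it.

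Hence, after $M_1,M_2,M_3$, the only visits to $\{\|w\|=k\}$ have the form $xx$. A second round of $M_1,M_2,M_3$ erases these. Thus after $6k$ operations the word is empty.

\head{Step 3. Conclusion.} Now $\beta$ lies in the same disk as $\beta_0$, and agrees with $\beta_0$ outside a compact set. After composing with an element supported in that disk, the resulting homeomorphism is the identity near $\beta_0$. It is then compactly supported in the annulus $S_B\setminus\beta_0$. It has no twisting there, since it belongs to $G_{S_B}$, so it is negligible. Therefore $|\varphi(u)|\le C\Delta(k+1)$, and Lemma \ref{lem:phiB}(1) finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $\psi=\varphi-\sum_B\varphi_B$, where the sum is over the blocks that are pairs of pants. Its defect is at most $C\Delta$. By Lemmas \ref{lem:negl} and \ref{lem:phiB}(2), it satisfies the hypothesis of Lemma \ref{lem:tree}. Each step of a chain defining $d_\cA$ moves a bounded distance in the tree of blocks. So Lemma \ref{lem:tree} applies with $k\le C\,D_\cA(f)$. Adding the bounds of Lemma \ref{lem:pants} gives the result.
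\end{proof}

\section{Proofs of Theorems A and B}\label{sec:proofs}

The constants in Section \ref{sec:upper} do not depend on $\varphi$. We may thus apply its bounds after any change of coordinates: for $h\in\Homeo(S)$, the map $u\mapsto\varphi(h^{-1}uh)$ is a homogeneous quasimorphism on $G$ with the same defect as $\varphi$.

\subsection{Higher genus}

\begin{proof}[Proof of Theorem \ref{A}]
Proposition \ref{prop:pos} gives one implication, and Proposition \ref{prop:chiral} gives the last assertion. Suppose now that $f$ has no crossing periodic orbits, and let $\Lambda$ be the lamination of Theorem \ref{thm:GGL}. It has finitely many minimal sublaminations, and every half-leaf is asymptotic to a leaf of one of them \cite{CEG}. Fix a number $L>0$.

\head{Step 1. Coordinates in which $\Lambda$ is short.} For each minimal sublamination that is not a closed geodesic, choose a short transverse geodesic arc, disjoint from the other minimal sublaminations and the other arcs. As there is no closed leaf, we can take the arc so short that every leaf segment between two successive returns to it has length at least $L$. By minimality, these lengths are bounded above.

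Contract the arc to a point, and keep one return segment in each homotopy class. We obtain an embedded bouquet of essential, pairwise non-homotopic loops. A leaf segment of length $t$ is homotopic, apart from two ends of bounded length, to a path of at most $t/L$ edges in this bouquet.

Let $\Theta$ be the disjoint union of these bouquets and of the closed leaves of $\Lambda$. Its number of edges is bounded in terms of the genus. So $\Theta$ belongs to one of finitely many classes under $\Homeo(S)$, and this list of classes does not depend on $L$. In each class, fix once and for all a representative in which the images of the closed leaves are geodesics, and a pants decomposition $\cA$ containing them. Choose $h\in\Homeo(S)$ taking $\Theta$ to its representative, and a lift $\wt h$ of $h$.

Let $\gamma$ be a unit speed lift of a leaf of a minimal sublamination. We claim that
\begin{equation}\label{eq:short}
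\limsup_{t\to\infty}\frac{d_\cA\bigl(\wt h\gamma(0),\wt h\gamma(t)\bigr)}{t}\le\frac{C_1}{L},
\end{equation}
where $C_1$ depends only on $S$. If the leaf is closed, $\wt h\gamma$ stays near one lift of a curve of $\cA$, and the left side is zero. Otherwise \eqref{eq:short} holds because the edges of the finitely many representatives have bounded length.

\head{Step 2. The displacement of the iterates.} The functions
\[F_n(x)=d_\cA\bigl(\wt h\wt x,\wt h\wt f^n\wt x\bigr)\]
are well defined on $S$, upper semicontinuous and subadditive along orbits. Let $\mu$ be an ergodic measure, and note that $\vartheta_\mu\le d(\wt f,\id)$. The map $\wt h$ is a quasi-isometry, so it preserves sublinear errors. If $\vartheta_\mu=0$, then $F_n/n\to0$ almost everywhere. If $\vartheta_\mu>0$, Theorem \ref{thm:GGL} and \eqref{eq:short} give
\[\lim_n F_n/n\le C_1\,d(\wt f,\id)/L\qquad\mu\text{-almost everywhere.}\]
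For an upper semicontinuous subadditive sequence, $\lim_n\max F_n/n$ is the supremum of these limits over all ergodic measures \cite[Theorem A.3]{Mor}. Hence
\[\lim_n\frac{D_\cA(hf^nh^{-1})}{n}\le \frac{C_1\,d(\wt f,\id)}{L}.\]

\head{Step 3. Conclusion.} Let $\varphi$ be a homogeneous quasimorphism. Apply Proposition \ref{prop:upper} to the quasimorphism $u\mapsto\varphi(h^{-1}uh)$ at $hf^nh^{-1}$, divide by $n$, and let $n\to\infty$. We get
\[|\varphi(f)|\le C\,C_1\,\Delta(\varphi)\,d(\wt f,\id)/L.\]
Only finitely many pants decompositions $\cA$ occur, so $C$ can be taken independent of $L$. Letting $L\to\infty$ gives $\varphi(f)=0$. Therefore $\scl(f)=0$.
\end{proof}

\subsection{The torus}

\begin{proof}[Proof of Theorem \ref{B}]
If $\rho(\wt f)$ has nonempty interior, the statement follows from Theorem \ref{thm:lox} and Proposition \ref{prop:chiral}. Suppose that the interior is empty, and let $\varphi$ be a homogeneous quasimorphism. On the torus all blocks are annuli, so Lemma \ref{lem:tree} applies to $\varphi$ itself.

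Let $\ell:\R^2\to\R$ be a primitive integral linear form. Conjugating by a linear automorphism that turns $\ell$ into the second coordinate, we obtain
\[|\varphi(f^n)|\le C\Delta(\varphi)\bigl(1+\operatorname{osc}\,\ell\circ(\wt f^n-\id)\bigr),\]
where $\operatorname{osc}$ denotes the oscillation and $C$ does not depend on $\ell$. After dividing by $n$, the oscillation converges to the length of the interval $\ell(\rho(\wt f))$ \cite{MZ}. So $|\varphi(f)|$ is at most $C\Delta(\varphi)$ times this length.

The rotation set is a point or a segment. By Dirichlet's approximation theorem, we can choose $\ell$ so that this length is as small as we like. Hence $\varphi(f)=0$, and $\scl(f)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Suppose that $\scl(f)>0$. In genus at least two, $f$ has positive entropy by Theorem \ref{A} and Proposition \ref{prop:pos}. On the torus, it has positive entropy by Theorem \ref{B} and \cite{LM}. So every homogeneous quasimorphism vanishes on maps of zero entropy, and is bounded on products of a fixed number of them. Nonzero homogeneous quasimorphisms exist \cite{BHW}, and they are unbounded.
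\end{proof}

\end{document}
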